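\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathscr F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\bar\beta}
\DeclareMathOperator{\Var}{Var}

\title{The sharp drift threshold for reaction--diffusion equations\\ with multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stochastic heat equation on the circle with multiplicative space--time white
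noise and a drift in the Besov--H\"older space $C^\alpha$. Strong existence, pathwise
uniqueness and stability are proved for every $\alpha>-2$, for nondegenerate diffusion
coefficients of H\"older regularity above $\max\{3/4,-\alpha\}$. Earlier results reach $-1$
for pathwise uniqueness and, with additive noise, $-3/2$ for weak uniqueness. The threshold
is optimal: the solution is not a continuous function of the drift in $C^{-2}$.
\end{abstract}

\tableofcontents

\section{Introduction}
The subject of this paper is the equation
\begin{equation}\label{SHE}
(\partial_t-\Delta)u=b(u)+\sigma(u)\xi,\qquad u(0,\cdot)=u_0,
\end{equation}
on the torus $\T=\R/\mathbb Z$, where $\xi$ is space--time white noise, $\sigma$ does not
degenerate, and $b$ is a distribution of class $C^\alpha$. We prove that \eqref{SHE} is
strongly well-posed for all $\alpha>-2$, and that continuous dependence on $b$ breaks down
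at $\alpha=-2$.

Consider first additive noise. Gy\"ongy and Pardoux \cite{GP} obtained strong well-posedness
for measurable drifts. Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM} used the stochastic
sewing lemma \cite{Le} to reach $\alpha>-1$, together with some drifts of regularity $-1$
such as finite measures. They also constructed weak solutions for $\alpha>-3/2$. Butkovsky
and Mytnik \cite{BM} proved uniqueness in law in the latter range. As far as we know,
pathwise uniqueness for general $b\in C^\alpha$ was open for $\alpha\le-1$, and no solution
theory was available for $\alpha\le-3/2$.

For multiplicative noise, measurable drifts were treated by Bally, Gy\"ongy and Pardoux
\cite{BGP}. The work closest to ours is that of Dareiotis, Holland and L\^e \cite{DHL}, who
proved strong well-posedness for $\alpha>-1$ and $\sigma\in C^4$ by stochastic sewing and
Malliavin calculus. Rougher $\sigma$ have been studied when the drift is a function. With
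Lipschitz drift, pathwise uniqueness holds on the line for H\"older exponents above $3/4$
\cite{MP} and equal to $3/4$ \cite{LXY}, even if $\sigma$ vanishes. For nondegenerate
$\sigma$ and measurable drift, Han \cite{Han2} proved uniqueness in law for every positive
exponent.

We extend the theorem of \cite{DHL} from $\alpha>-1$ to $\alpha>-2$, and we only need
$\sigma\in C^\beta$ with $\beta>\max\{3/4,-\alpha\}$. Thus Lipschitz $\sigma$ suffices in the
range of \cite{DHL}, and $\sigma\in C^2$ suffices throughout. For $\alpha>-3/2$ the result
holds for the regularised solutions of \cite{ABLM,BM,DHL}. In particular, on the torus it
upgrades the weak uniqueness of \cite{BM} to pathwise uniqueness. For $\alpha\le-3/2$ we use
a notion of controlled solution, in the spirit of \cite{Gub,DD}. In all cases the solution is
the limit of the classical solutions along every smooth approximation of $b$.

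Several ingredients come from earlier work. Generalised couplings were applied to uniqueness
by Kulik and Scheutzow \cite{KS}, to the heat equation by Han \cite{Han1}, and to
distributional drifts in \cite{BM}. Girsanov's theorem is combined with comparison in
\cite{GP,BGP}, and \cite{BM} uses comparison to obtain strong uniqueness for some scalar
SDEs. Short-time Gaussian approximation is the basis of \cite{DR}. In \cite{Han2} it is
applied to the Littlewood--Paley blocks of $\sigma^2$, together with decorrelation in space.
The main new points here are a way to turn a generalised coupling into a pathwise estimate,
and a cancellation which removes the obstruction at $\alpha=-3/2$.

Sections \ref{sec:not} and \ref{sec:main} contain the notation, the results and an outline of
the argument. General tools are gathered in Section \ref{sec:prelim}. Section \ref{sec:mean}
computes the conditional mean of one frequency of the drift, and Section \ref{sec:reg}
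derives regularisation estimates from it. These give an a priori bound in Section
\ref{sec:apriori} and a stability estimate in Section \ref{sec:stab}. The two theorems are
proved in Sections \ref{sec:proof} and \ref{sec:sharp}.

\section{Notation}\label{sec:not}
Let $(\Omega,\F,(\F_t)_{t\in[0,1]},\mathbb P)$ satisfy the usual conditions and carry an
$(\F_t)$-white noise $\xi$ on $[0,1]\times\T$. The filtration may be larger than the one
generated by $\xi$. We write $\E^s=\E(\cdot\,|\F_s)$ and $L_p=L_p(\Omega)$ with
$p\in[2,\infty)$, and we take jointly measurable versions of all random fields. Space--time
points are denoted by $z=(r,y)$ and $z'=(r',y')$. The length of an interval $[s,t]$ is
denoted by $\ell$.

Let $p_t$ and $P_t$ be the heat kernel and the heat semigroup on $\T$. For $t\in(0,1]$,
\begin{equation}\label{heat}
\|p_t(x,\cdot)\|_{L_2(\T)}^2\asymp t^{-1/2},\qquad
|\partial_xp_t|+t^{1/2}|\partial_tp_t|\lesssim t^{-1/2}p_{2t}.
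\end{equation}
We set
\[
I_{s,t}[F](x)=\int_s^t\!\!\int_\T p_{t-r}(x,y)F(r,y)\,dy\,dr,\qquad
M_{s,t}[F](x)=\int_s^t\!\!\int_\T p_{t-r}(x,y)F(r,y)\,\xi(dy,dr).
\]
The Burkholder--Davis--Gundy (BDG) inequality gives
\begin{equation}\label{BDG}
\|M_{s,t}[F](x)\|_{L_p}\lesssim\ell^{1/4}\sup_{z\in[s,t]\times\T}\|F(z)\|_{L_p}.
\end{equation}
For bounded $F$, the increments of $I_{s,t}[F](x)$ and $M_{s,t}[F](x)$ in $(t,x)$ have
$L_p$-norm at most $C\|F\|_\infty(|t-t'|^{1/4}+|x-x'|^{1/2})$.

The letters $k,l,K,N$ range over $\{1,2,4,\dots\}$. Fix an \emph{even} real function
$\psi\in C_c^\infty((-2,2))$ which equals $1$ on $[-1,1]$, and let $S_N$ be the Fourier
multiplier on $\R$ with symbol $\psi(\cdot/N)$. The blocks of a distribution $b$ are
$b_1=S_1b$ and $b_k=(S_k-S_{k/2})b$ for $k\ge2$. For $\alpha<0$ we put
$\|b\|_{C^\alpha}=\sup_kk^{\alpha}\|b_k\|_\infty$, so that
$C^\alpha=\mathscr B^\alpha_{\infty,\infty}$. For noninteger $\beta>0$, $C^\beta$ is the usual
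space of bounded H\"older functions. The elements of $C^\infty$ are bounded together with all
their derivatives. We say that $b^n\to b$ in $C^{\alpha-}$ if $(b^n)$ is bounded in
$C^\alpha$ and converges to $b$ in $C^{\alpha'}$ for all $\alpha'<\alpha$.

\section{Formulation and main result}\label{sec:main}
\subsection{Formulation and main result}
\begin{assumption}\label{ass}
We have $b\in C^\alpha$ and $\sigma\in C^\beta$, where
\[
\alpha\in(-2,0),\qquad \max\{3/4,-\alpha\}<\beta<2,\qquad\beta\ne1.
\]
Moreover $\sigma^2\ge\mu^2$ for some $\mu>0$, and $u_0\in C(\T)$ is deterministic.
\end{assumption}
The restrictions $\beta<2$ and $\beta\neq1$ cost nothing, because $\beta$ can be decreased.

Let $u$ be a continuous adapted field with $u(0,\cdot)=u_0$, and write $u_t=u(t,\cdot)$. Its
drift and the increments of the drift are
\[
D_t=u_t-P_tu_0-M_{0,t}[\sigma(u)],\qquad D_{s,t}=D_t-P_{t-s}D_s .
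\]
For $t\ge s$ we also set
\[
Z^s_t=P_{t-s}u_s,\qquad X^s_t=Z_t^s+M_{s,t}[\sigma(Z^s)],\qquad
J_{s,t}=\lim_{N\to\infty}I_{s,t}[S_Nb(X^s)].
\]
Given $\F_s$, the field $X^s$ is Gaussian. The limit exists in $L_p$ by Lemma \ref{lem:J}.

\begin{definition}[Regularised solution, \cite{ABLM,BM,DHL}]\label{def:reg}
The field $u$ is a \emph{regularised solution} of \eqref{SHE} if
\begin{equation}\label{drift}
\sup_{t,x}\big|D_t(x)-I_{0,t}[b^n(u)](x)\big|\to0\quad\text{in probability}
\end{equation}
whenever $C^\infty\ni b^n\to b$ in $C^{\alpha-}$. It is of class $\mathscr U^\gamma$ if for
every $p$ we have $\|D_{s,t}(x)\|_{L_p}\le C_p\ell^\gamma$, uniformly in $s,t,x$.
\end{definition}

\begin{definition}[Controlled solution]\label{def:con}
The field $u$ is a \emph{controlled solution} of \eqref{SHE} if \eqref{drift} holds for the
sequence $(S_Nb)_N$, and there is $\gamma\in(\frac{1-\alpha}4,\frac34]$ such that for every
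$p$, uniformly in $0<s<t\le1$ and $x$,
\begin{equation}\label{con}
\|D_{s,t}(x)\|_{L_p}\le C_p\,\ell^{1/2},\qquad
\|D_{s,t}(x)-J_{s,t}(x)\|_{L_p}\le C_p\,\ell^\gamma s^{-1/4}.
\end{equation}
\end{definition}

For $b\in C^\infty$, the controlled solutions are exactly the classical mild solutions, since
then $S_Nb\to b$ uniformly and $|D_{s,t}|+|J_{s,t}|\lesssim\ell$.

\begin{theorem}[Well-posedness]\label{thm:main}
Let Assumption \ref{ass} hold.
\begin{enumerate}[(i)]
\item Equation \eqref{SHE} has a controlled solution $u$ which is adapted to the filtration
generated by $\xi$. Every controlled solution is indistinguishable from $u$.
\item Let $\tilde u$ be the controlled solution with $\tilde b\in C^\alpha$ in place of $b$.
For every $p$,
\[
\Big\|\sup_{t,x}|u(t,x)-\tilde u(t,x)|\Big\|_{L_p}\le C\|b-\tilde b\|_{C^\alpha}^{\theta}.
\]
Here $\theta=\theta(p,\alpha,\beta)>0$, and $C$ depends only on $p,\alpha,\beta,\mu$ and on
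upper bounds for $\|b\|_{C^\alpha}$, $\|\tilde b\|_{C^\alpha}$, $\|\sigma\|_{C^\beta}$ and
$\|u_0\|_\infty$. Moreover, if $C^\infty\ni b^n\to b$ in $C^{\alpha-}$, then the mild
solutions with drifts $b^n$ converge to $u$ in $L_p(\Omega;C([0,1]\times\T))$.
\item If $\alpha>-3/2$, then $u$ is a regularised solution of class $\mathscr U^{5/8}$. Every
regularised solution of class $\mathscr U^\gamma$ with $\gamma\ge\frac12$ and
$\gamma>\frac{1-\alpha}4$ is indistinguishable from $u$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Optimality]\label{thm:sharp}
Let $\sigma\equiv\sqrt2$. There exist $u_0\in C(\T)$ and $b^n\in C^\infty$ with
$\|b^n\|_{C^{-2}}\to0$ such that the corresponding solutions at time $1$ do not converge in
law to the solution with zero drift.
\end{theorem}

Hence Theorem \ref{thm:main}(ii) is false for every $\alpha\le-2$.

\begin{remark}
In \cite{DHL}, $b$ lies in the closure of $C^\infty$ in $C^\alpha$, and \eqref{drift} is
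required for sequences converging in that norm. The sequence $(S_Nb)$ is then admissible, and
it is the only one used in our uniqueness proof. By \cite[Lemma 9.1]{DHL}, the uniqueness
class of that paper is contained in $\mathscr U^{1/2-\alpha/4}$. So it is covered by (iii),
as is the class $\mathscr U^{5/8}$ of \cite{BM}.
\end{remark}

\begin{remark}
As in \cite{ABLM,BM,DHL}, uniqueness holds within a regularity class. For $\alpha\le-3/2$ we
do not claim \eqref{drift} for arbitrary approximations, because our proof uses that $\psi$
is even. We do not prove that the condition on $\beta$ is optimal, and Theorem
\ref{thm:sharp} does not exclude a renormalised theory for $\alpha\le-2$.
\end{remark}

\subsection{Overview of methods of proofs}
Let $u^N$ solve the equation with mollified coefficients. In a generalised coupling one adds
a control $h$ to the drift of $u^N$, so that the resulting field $v$ stays close to a given
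solution $u$. If $h$ is small in $L_2$, then $v$ and $u^N$ are close in law, which gives weak
uniqueness. We arrange that $|h|\le\bar h$ for a deterministic $\bar h$ which is small in
$L_2$. Then $v$ and $u^N$ both lie between the solutions with controls $-\bar h$ and
$\bar h$. These two are ordered and close in law, hence close in $L_1(\Omega)$. So $u^N$ is
close to $u$ itself.

To show that a small control suffices, we treat the blocks $b_k$ one at a time. Put
$a=-\alpha$. The block $b_k$ has size $k^a$, and the noise averages it out in a time of order
$k^{-4}$. We split $b_k(u)$ into its conditional mean at this time lag and a fluctuation. The
fluctuation decorrelates in space as well as in time. It acts like a white noise whose
coefficient has Lipschitz constant $k^{a-2}$, and this is summable for $a<2$. The conditional
mean is found by a first order expansion around $X^s$, which replaces the Malliavin calculus
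of \cite{DHL}.

The expansion leaves one significant term, in which $b_k'$ interacts with the blocks of
comparable frequency. Its size is $k^{2a-3}$, which explains the threshold $-3/2$. However,
the two Gaussian variables in this term are almost exchangeable. To leading order it is
therefore the derivative of a function of size $k^{2a-4}$, much as $2b_k'b_k=(b_k^2)'$. We
exploit this by conditioning further and further into the past.

\section{Preliminaries}\label{sec:prelim}
Assumption \ref{ass} is in force until the end of Section \ref{sec:proof}. Changing the sign
of $\xi$ if necessary, we take $\sigma\ge\mu$. Put $a=-\alpha$ and $\bb=\beta\wedge1$, and fix
$\gamma\in(\frac{1+a}4,\frac34]$. Fix also $\kappa>0$ with
$\kappa\le\min\{1,\beta-a,4\gamma-1-a\}$, and with $\kappa\le3-2a$ in case $a<3/2$. Then
\begin{equation}\label{exp}
a-2<-\kappa,\qquad a-1-\bb\le a-2\bb\le a-\beta\le-\kappa .
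\end{equation}

\subsection{Moment bounds}
Most estimates involve a parameter $N\ge4$, and arbitrarily small powers of $N$ may be lost.
Borrowing a convention from random matrix theory, for random $F$ and deterministic $Y$ we
write
\[
F\prec Y\qquad\text{if}\qquad\|F\|_{L_p}\le C_{p,\eps}N^\eps Y\quad
\text{for all }p<\infty,\ \eps>0 .
\]
The constants are uniform in $N$, in frequencies, and in time and space variables. They may
depend on the exponents, on $\mu$, on bounds for the norms in Assumption \ref{ass}, and on the
constants in the hypotheses at hand. The relation $\prec$ is compatible with products,
conditional expectations, integration against deterministic kernels, sums of $O(\log N)$
terms, and \eqref{BDG}. We call $F$ \emph{negligible} if $F\prec N^{-A}$ for every $A$.

Suppose that $f$ is a continuous field on $[0,1]\times\T$ or on $\T$, with
$\|f(z)\|_{L_q}\le A$ and $\|f(z)-f(z')\|_{L_q}\le B|z-z'|^{1/4}$, where $A\le B$.
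Interpolation and Kolmogorov's criterion give
\begin{equation}\label{kol}
\|\sup|f|\|_{L_q}\lesssim A^{1-\theta}B^\theta,\qquad\theta\in(0,1),\quad q>8/\theta .
\end{equation}
In particular, if $f\prec Y$ with $Y\ge N^{-C}$, and the increments of $f$ are
$\prec N^C|z-z'|^{1/4}$, then $\sup|f|\prec Y$.

The next lemma is a single-scale form of stochastic sewing \cite{Le}. In it, $\E^{r-\rho}F$
denotes the field $(r,y)\mapsto\E^{r-\rho}F(r,y)$.

\begin{lemma}\label{lem:lag}
Let $0<\rho\le s$, and let $F$ be adapted with $F\prec Y$ on $[s,t]\times\T$. Then
\[
I_{s,t}[F-\E^{r-\rho}F]\prec(\rho\ell)^{1/2}Y.
\]
\end{lemma}
\begin{proof}
This is trivial if $\ell\le\rho$. Otherwise cut $[s,t]$ at the points $s+j\rho$. The
contribution of $[s+j\rho,s+(j+1)\rho]$ is $\prec\rho Y$, is $\F_{s+(j+1)\rho}$-measurable,
and has mean zero given $\F_{s+(j-1)\rho}$. Apply Burkholder's inequality to the even and the
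odd $j$ separately.
\end{proof}

\subsection{Gaussian averaging}
If $f$ is bounded with spectrum in $\{\lambda/4\le|\zeta|\le4\lambda\}$ and $U$ is Gaussian,
then by \cite[Lemma 2.4]{BCD}
\begin{equation}\label{smooth}
|\E f(U)|\le Ce^{-c\lambda^2\Var U}\|f\|_\infty .
\end{equation}
For $k\ge2$, we call $g$ a \emph{$k$-block} if its spectrum lies in
$\{k/2\le|\zeta|\le2k\}$ and $\|g\|_\infty\lesssim k^a$. Then
$\|g^{(j)}\|_\infty\lesssim k^{a+j}$ by Bernstein's inequality. For $k\le4N$ we use the time
lag
\[
\tau_k=k^{-4}(\log N)^4,\qquad\text{so that}\quad k^{-4}\le\tau_k\prec k^{-4}.
\]
Note that $\tau_k\le1$ forces $k\ge2$. If $g$ is a $k$-block and $U$ is Gaussian given
$\F_s$, with conditional variance $\gtrsim\tau_k^{1/2}$, then \eqref{smooth} shows that
\begin{equation}\label{negl}
\E^sg^{(j)}(U)\ \text{ is negligible for each }j\ge0 .
\end{equation}

\begin{lemma}\label{lem:J}
For every continuous adapted $u$ and every $\eps>0$,
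\[
\|I_{s,t}[b_k(X^s)](x)\|_{L_p}\lesssim\min\{k^a\ell,\ k^{a-2+\eps}\ell^{1/2}\}.
\]
Consequently $J_{s,t}$ is well defined and $\|J_{s,t}(x)\|_{L_p}\lesssim\ell^{1-a/4-\eps}$.
In particular, $\|J_{s,t}(x)\|_{L_p}\lesssim\ell^{1/2+\kappa/4}$.
\end{lemma}
\begin{proof}
The first bound is trivial, so let $k\ge4$ and take $N=k$. The times $r\le s+\tau_k$
contribute at most $Ck^a(\tau_k\ell)^{1/2}$. For later times
$\E^{r-\tau_k}b_k(X^s(z))$ is negligible, and Lemma \ref{lem:lag} applies. To bound $J$, split
the sum over $k$ at $\ell^{-1/4}$.
\end{proof}

The following lemma captures the decorrelation in space.

\begin{lemma}\label{lem:space}
Let $g$ be a $k$-block, with $k\le4N$ and $\tau=\tau_k\le s$. For $i=1,2$ and
$z\in[s,t]\times\T$ let
\[
U^i(z)=m^i(z)+M_{r-\tau,r}[\varsigma^i(z,\cdot)](y),
\]
where $m^i(z)$ and $\varsigma^i(z,\cdot)$ are $\F_{r-\tau}$-measurable and
$\mu\le\varsigma^i\le C$. If $U^1-U^2\prec Y$ and $\varsigma^1-\varsigma^2\prec kY$ for some
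$Y\ge N^{-4}$, then
\[
I_{s,t}[g(U^1)-g(U^2)]\prec k^{a-2}(\ell+\tau)^{1/4}Y .
\]
\end{lemma}
\begin{proof}
It\^o's formula for the martingales $r'\mapsto\E^{r'}g(U^i(z))$ and \eqref{negl} show that,
up to a negligible term,
\[
g(U^1(z))-g(U^2(z))=M_{r-\tau,r}[\Xi(z,\cdot)](y),
\]
where
\[
\Xi(z,z')=\E^{r'}\big(g'(U^1(z))\varsigma^1(z,z')-g'(U^2(z))\varsigma^2(z,z')\big)
\prec k^{a+2}Y.
\]
By the stochastic Fubini theorem, the image of this field under $I_{s,t}[\cdot](x)$ is an
It\^o integral over $z'\in[s-\tau,t]\times\T$ with integrand
\[
\int_{r'\vee s}^{(r'+\tau)\wedge t}\!\!\int_\T p_{t-r}(x,y)p_{r-r'}(y,y')\,\Xi(z,z')\,dy\,dr
\prec\tau k^{a+2}Y\,p_{t-r'}(x,y').
\]
The BDG inequality and \eqref{heat} finish the proof.
\end{proof}

\subsection{Comparison and change of measure}
\begin{lemma}\label{lem:sandwich}
Let $B$ and $\Sigma\ge\mu$ be bounded Lipschitz functions. For bounded predictable $h$, let
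$v^h$ be the mild solution of $(\partial_t-\Delta)v=B(v)+h+\Sigma(v)\xi$ with $v_0=u_0$.
Suppose that $|h(r,y)|\le\bar h(r)$, where $\bar h$ is bounded and deterministic. Then for
every bounded nondecreasing $F$ and every $z$,
\[
\E|F(v^h(z))-F(v^0(z))|\le2\mu^{-1}\|F\|_\infty\|\bar h\|_{L_2([0,1])}.
\]
\end{lemma}
\begin{proof}
If $h^1\ge h^2$ then $v^{h^1}\ge v^{h^2}$. This is the comparison principle of \cite{DP}, and
its proof allows random $h^i$. Indeed, the difference $w$ solves
$(\partial_t-\Delta)w=A_1w+h^1-h^2+A_2w\xi$ with $w_0=0$ and bounded predictable $A_1,A_2$.
If $\xi$ is projected on finitely many Fourier modes, It\^o's formula for
$\|w^-\|_{L_2(\T)}^2$ and Gr\"onwall's lemma give $w\ge0$. The solutions of the projected
equations converge to $w$ in mean square.

Hence $v^h$ and $v^0$ lie between $v^{-\bar h}$ and $v^{\bar h}$, and the quantity to be
estimated is at most $\E F(v^{\bar h}(z))-\E F(v^{-\bar h}(z))$. By Girsanov's theorem,
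$v^{\pm\bar h}$ has the law of $v^0$ under a measure whose relative entropy with respect to
$\mathbb P$ is at most $\|\bar h\|_{L_2}^2/(2\mu^2)$. Pinsker's inequality gives
$|\E F(v^{\pm\bar h}(z))-\E F(v^0(z))|\le\mu^{-1}\|F\|_\infty\|\bar h\|_{L_2}$.
\end{proof}

\section{Gaussian approximation}\label{sec:mean}
Let $T\in[N^{-4},1]$ and $\omega(s)=(s\wedge T)^{-1/4}$. A continuous adapted field $u$ with
$u(0,\cdot)=u_0$ is called \emph{$T$-controlled} if
\begin{equation}\label{Tcon}
D_{s,t}\prec\ell^{1/2},\qquad D_{s,t}-J_{s,t}\prec\ell^\gamma\omega(s)
\qquad\text{whenever }\ell\le T.
\end{equation}
No equation is imposed on $u$. We also use this notion for other coefficients obeying the
same bounds as $(b,\sigma)$, and then $D$, $X^s$ and $J$ are formed with those coefficients.
Throughout this section and the next, $u$ is $T$-controlled and $k\le4N$.

\subsection{Expansion of the conditional mean}
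\begin{lemma}\label{lem:basic}
For $0\le r-s\le T$ we have
\begin{gather}
u(z)-Z^s(z)\prec(r-s)^{1/4},\qquad u(z)-X^s(z)\prec(r-s)^{(1+\bb)/4},\label{approx}\\
u(s,y)-u(s,y')\prec|y-y'|^{1/2}+|y-y'|\,\omega(s)^2.\label{space}
\end{gather}
If $T=1$, then $u\prec1$, and the increments of $u-P_\cdot u_0$ are $\prec|z-z'|^{1/4}$.
\end{lemma}
\begin{proof}
We have $u_r-Z^s_r=D_{s,r}+M_{s,r}[\sigma(u)]$ and
$u_r-X_r^s=D_{s,r}+M_{s,r}[\sigma(u)-\sigma(Z^s)]$. So \eqref{approx} follows from
\eqref{BDG}.

In \eqref{space} only the drift needs an argument. Cut $[0,s]$ at the distances $2^{-i}T$ and
$iT$ from $s$, where $i\ge1$. By \eqref{heat}, a piece $[s_1,s_2]$ contributes
$\prec(s_2-s_1)^{1/2}\min\{1,|y-y'|(s-s_2)^{-1/2}\}$ to $D_s(y)-D_s(y')$. The sum of these
bounds is at most a constant times
\[
\sum_{i\ge1}\min\{(2^{-i}T)^{1/2},|y-y'|\}+\sum_{1\le i\le1/T}|y-y'|\,i^{-1/2}
\lesssim|y-y'|^{1/2}+|y-y'|T^{-1/2}.
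\]
For the last claim, use also $D_t-D_s=D_{s,t}+(P_{t-s}D_s-D_s)$.
\end{proof}

For a power of two $\Lambda\ge2$, put
\[
f_k=\sum_{k/\Lambda\le l\le\Lambda k}b_l .
\]
We fix $\Lambda$ in the next proof. It depends only on $\mu$ and the bound for
$\|\sigma\|_\infty$.

\begin{lemma}\label{lem:mean}
Let $g$ be a $k$-block, $\tau=\tau_k\le\min\{T,r/2\}$ and $s=r-\tau$. Then
\begin{equation}\label{mean}
\E^sg(u(z))-\E^s\Big(g'(X^s(z))\,I_{r-\tau/2,r}[f_k(X^s)](y)\Big)\prec k^{-\kappa}\omega(r).
\end{equation}
In particular, if $a<3/2$, then $\E^sg(u(z))\prec k^{-\kappa}\omega(r)$.
\end{lemma}
\begin{proof}
Write $X=X^s$ and $Z=Z^s$. Put $\Upsilon=M_{s,r}[\sigma'(Z)(X-Z)](y)$ if $\beta>1$, and
$\Upsilon=0$ if $\beta<1$. By \eqref{approx}, Taylor's formula for $\sigma$, and \eqref{Tcon},
\[
u(z)-X(z)-\Upsilon-J_{s,r}(y)\prec\tau^{(1+\beta)/4}+\tau^\gamma\omega(r).
\]
Taylor's formula for $g$ and \eqref{exp} now give
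\[
g(u(z))-g(X(z))-g'(X(z))\big(\Upsilon+J_{s,r}(y)\big)
\prec k^{a-2\bb}+k^{a-\beta}+k^{a+1-4\gamma}\omega(r)\lesssim k^{-\kappa}\omega(r).
\]
The term $\E^sg(X(z))$ is negligible by \eqref{negl}. Given $\F_s$, the variable $\Upsilon$
belongs to the second Wiener chaos. Two Gaussian integrations by parts show that
$\E^s(g'(X(z))\Upsilon)$ is a bounded $\F_s$-measurable multiple of $\E^sg'''(X(z))$. So it
is negligible as well.

With $s'=r-\tau/2$ we have $J_{s,r}=P_{\tau/2}J_{s,s'}+\sum_lI_{s',r}[b_l(X)]$. The first
term is $\F_{s'}$-measurable and $\E^{s'}g'(X(z))$ is negligible, so this term can be
dropped.

Now let $r'\in[s',r]$ and condition on $\F_s$. The variables $X(z)$ and $X(z')$ are jointly
Gaussian, with standard deviations comparable to $\tau^{1/4}$. Suppose that $l>\Lambda k$.
Write $X(z')=m'+\theta'G$ and $X(z)=U+\theta G$, where $G$ is standard Gaussian and
independent of $U$. Then $\theta'\asymp\tau^{1/4}$ and $|\theta|\le C\theta'$. If $\Lambda$ is
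large, the function $x\mapsto g'(U+\theta x)b_l(m'+\theta'x)$ has spectrum in
$\{\theta'l/4\le|\zeta|\le4\theta'l\}$. For $l<k/\Lambda$ we exchange the roles of $z$ and
$z'$. In both cases \eqref{smooth} yields
\[
\big|\E^s\big(g'(X(z))b_l(X(z'))\big)\big|
\lesssim k^{a+1}l^a\exp\big(-c(1\vee l/k)^2(\log N)^2\big).
\]
The sum over these $l$ is negligible, which proves \eqref{mean}. Finally, the second term in
\eqref{mean} is bounded by $Ck^{2a+1}\tau\prec k^{2a-3}$.
\end{proof}

\subsection{The resonant term}
Suppose that $a\ge3/2$, so that $\bb=1$. Fix $k\ge2$, write $\tau=\tau_k$, and set
\[
H(m,d)=k^{-2a}\,b_k'(m+d/2)\,f_k(m-d/2).
\]
The derivatives of $H$ of order $j$ are $O(k^{1+j})$. The cancellation that we need is
\begin{equation}\label{cancel}
H(m,d)+H(m,-d)=\partial_mQ(m,d),\qquad\text{where }|\partial_d^jQ|\lesssim k^j.
\end{equation}
To prove it, let $\phi$ be the derivative of the convolution kernel of $S_k-S_{k/2}$. Then
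$b_k'=\phi*f_k$ and $\int|\theta\phi(\theta)|\,d\theta\lesssim1$. Since $\psi$ is even, $\phi$
is odd. Hence \eqref{cancel} holds with
\[
Q(m,d)=-k^{-2a}\int_\R\phi(\theta)\int_0^\theta
f_k(m+d/2+\eta-\theta)\,f_k(m-d/2+\eta)\,d\eta\,d\theta .
\]

Let $\mathscr N(z)=\{z':r-\tau/2\le r'<r,\ |y-y'|\le\tau^{1/2}\log N\}$. For
$z'\in\mathscr N(z)$ and $\rho\in[\tau,r]$ put $V=M_{r-\rho,\cdot}[1]$ and
\[
V_+=\tfrac12(V(z)+V(z')),\qquad V_-=V(z)-V(z'),\qquad
\Gamma_\rho(m,d,\varsigma)=\E H(m+\varsigma V_+,d+\varsigma V_-).
\]

\begin{lemma}\label{lem:Gamma}
Uniformly in $m,d\in\R$ and $\varsigma\in[\mu,\|\sigma\|_\infty]$, the function
$\Gamma=\Gamma_\rho$ satisfies
\[
|\partial_d\Gamma|\prec k^2,\qquad
|\Gamma|+\rho^{1/4}|\partial_m\Gamma|+|\partial_\varsigma\Gamma|\prec\rho^{-1/4}+k^2|d|.
\]
\end{lemma}
\begin{proof}
Let $v_\pm=\Var V_\pm$ and $\chi=\E V_+V_-=\frac12(\Var V(z)-\Var V(z'))$. By \eqref{heat},
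the positivity of $p$, and the bound on the increments of $V$,
\[
v_+\asymp\rho^{1/2},\qquad(r-r')^{1/2}\lesssim v_-\prec k^{-2},\qquad
|\chi|\lesssim(r-r')\rho^{-1/2}.
\]
We claim that
\begin{align}
|\partial_m^i\partial_d^j\Gamma|&\prec\rho^{-i/4}k^{j+1}&&\text{for all }i,j,\label{G1}\\
|\partial_m^i\partial_d^j\Gamma|&\prec\rho^{-i/4}k^{j}(\rho^{-1/4}+k^2|d|)
&&\text{for even }j.\label{G2}
\end{align}
The lemma follows from these bounds and the identity
$\partial_\varsigma\Gamma=\varsigma(v_+\partial_m^2+2\chi\partial_m\partial_d
+v_-\partial_d^2)\Gamma$.

If $\rho\le C\tau$, then $k\prec\rho^{-1/4}$, and both claims follow from the bounds on $H$.
Let $\rho>C\tau$ with $C$ a large constant. Write $V_+=\theta V_-+V^\perp$ with $V^\perp$
independent of $V_-$. Since $\Var(\theta V_-)=\chi^2/v_-\lesssim\tau^{1/2}$, we have
$\Var V^\perp\asymp\rho^{1/2}$. Let $\bar H$ and $\bar Q$ be the convolutions of $H$ and $Q$
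in the variable $m$ with the law of $\varsigma V^\perp$. Then
\[
\Gamma=\E\bar H(m+\varsigma\theta V_-,d+\varsigma V_-),\qquad
|\partial_m^i\partial_d^j\bar H|\lesssim\rho^{-i/4}k^{j+1},\qquad
|\partial_m^i\partial_d^j\bar Q|\lesssim\rho^{-i/4}k^{j}.
\]
This proves \eqref{G1}, which in turn reduces \eqref{G2} to the case $d=0$. Removing the
shift $\varsigma\theta V_-\prec k^{-1}$ changes $\partial_m^i\partial_d^j\Gamma$ by
$\prec\rho^{-(i+1)/4}k^j$. As $V_-$ is symmetric and $j$ is even, \eqref{cancel} shows that
what remains is
\[
\E\,\partial_m^i\partial_d^j\bar H(m,\varsigma V_-)
=\tfrac12\E\,\partial_m^{i+1}\partial_d^j\bar Q(m,\varsigma V_-)
=O(\rho^{-(i+1)/4}k^j).\qedhere
\]
\end{proof}

For $s=r-\rho$ define the $\F_s$-measurable variables
\begin{gather*}
m^s=\tfrac12(Z^s(z)+Z^s(z')),\qquad d^s=Z^s(z)-Z^s(z'),\qquad\varsigma^s=\sigma(Z^s(z)),\\
\Psi_\rho(z)=k^{2a}\int_{\mathscr N(z)}p_{r-r'}(y,y')\,
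\Gamma_\rho(m^s,d^s,\varsigma^s)\,dz'.
\end{gather*}
When $a<3/2$ we set $\Psi_\rho=0$ instead.

\begin{lemma}\label{lem:Psi}
Let $\tau=\tau_k\le\rho\le\min\{T,r/2\}$ and $\omega=\omega(r)$.
\begin{enumerate}[(a)]
\item $\E^{r-\tau}b_k(u(z))-\Psi_\tau(z)\prec k^{-\kappa}\omega$.
\item $\Psi_\rho(z)\prec k^{-\kappa}\rho^{-1/4}\omega$.
\item If $2\rho\le\min\{T,r/2\}$, then
$\E^{r-2\rho}\Psi_\rho(z)-\Psi_{2\rho}(z)\prec k^{-\kappa}\omega^2$.
\item Let $v$ be $T$-controlled for coefficients $(\tilde b,\tilde\sigma)$ such that
$\tilde b_l=b_l$ for $l\le\Lambda k$ and $\|\sigma-\tilde\sigma\|_\infty\lesssim W^{\bb}$. If
$E$ is an event with $\one_E(u-v)(r-\rho,\cdot)\prec W$, then
$\one_E(\Psi^u_\rho(z)-\Psi^v_\rho(z))\prec k^{-\kappa}\rho^{-1/2}\omega W$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $a<3/2$ only (a) has content, and it is part of Lemma \ref{lem:mean}. Let $a\ge3/2$. The
kernel in the definition of $\Psi_\rho$ has mass at most
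$k^{2a}\tau\prec k^{2a-4}\le k^{-\kappa}$. So it suffices to estimate the integrands for a
fixed $z'\in\mathscr N(z)$.

Let $s=r-\rho$ and $\langle y_1\rangle=1+|y_1-y|\rho^{-1/2}$. Note that
$\langle y'\rangle\prec1$, $\omega(s)\asymp\omega$ and $\rho^{1/4}\omega\le1$. By \eqref{heat},
for any field $F$ on $\T$,
\begin{equation}\label{kernel}
F(y_1)\prec Y\langle y_1\rangle\quad\Longrightarrow\quad
P_\rho F(y)-P_{\rho-(r-r')}F(y')\prec k^{-2}\rho^{-1/2}Y .
\end{equation}
By \eqref{space}, $u_s(y_1)-u_s(y)\prec\rho^{1/4}\omega\langle y_1\rangle$. Hence
\begin{equation}\label{dbound}
k^2d^s\prec\rho^{-1/4}\omega,
\end{equation}
and $Z^s(z_1)-Z^s(z)\prec\rho^{1/4}\omega\langle y_1\rangle$ for
$z_1=(r_1,y_1)\in[s,r]\times\T$. Let $\bar X^s=Z^s+\varsigma^sM_{s,\cdot}[1]$. The BDG
inequality and \eqref{approx} give
\begin{equation}\label{frozen}
|X^s(z_1)-\bar X^s(z_1)|+|u(z_1)-\bar X^s(z_1)|\prec\rho^{1/2}\omega\langle y_1\rangle .
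\end{equation}
By construction,
\begin{equation}\label{Gid}
\Gamma_\rho(m^s,d^s,\varsigma^s)
=k^{-2a}\,\E^s\big(b_k'(\bar X^s(z))f_k(\bar X^s(z'))\big).
\end{equation}

For (a), take $\rho=\tau$ and $g=b_k$ in \eqref{mean}. The part of the integral outside
$\mathscr N(z)$ is negligible, by the Gaussian decay of $p$. Replacing $X^s$ by $\bar X^s$
changes the normalised integrand by $\prec k^2\tau^{1/2}\omega\prec\omega$. Now use
\eqref{Gid}. Part (b) follows from Lemma \ref{lem:Gamma} and \eqref{dbound}.

For (c), let $s'=r-2\rho$. Define $\bar m,\bar d$ like $m^s,d^s$, but with $u_s$ replaced by
$\bar X^{s'}_s$. By \eqref{Gid} and the tower property,
\[
\E^{s'}\Gamma_\rho(\bar m,\bar d,\varsigma^{s'})
=\Gamma_{2\rho}(m^{s'},d^{s'},\varsigma^{s'}).
\]
Using \eqref{frozen} with lag $2\rho$, together with \eqref{kernel} and \eqref{approx}, we get
\[
m^s-\bar m\prec\rho^{1/2}\omega,\qquad d^s-\bar d\prec k^{-2}\omega,\qquad
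\varsigma^s-\varsigma^{s'}\prec\rho^{1/4}.
\]
In particular $\bar d$ also obeys \eqref{dbound}. By Lemma \ref{lem:Gamma} and the mean value
theorem,
\[
\Gamma_\rho(m^s,d^s,\varsigma^s)-\Gamma_\rho(\bar m,\bar d,\varsigma^{s'})
\prec\rho^{-1/2}\omega\cdot\rho^{1/2}\omega+k^2\cdot k^{-2}\omega
+\rho^{-1/4}\omega\cdot\rho^{1/4}\lesssim\omega^2 .
\]

In (d), the function $\Gamma_\rho$ is the same for $u$ and $v$. On $E$ its three arguments
differ by $\prec W$, $\prec k^{-2}\rho^{-1/2}W$ and $\prec W$ respectively. Apply the mean
value theorem in the same way.
\end{proof}

\section{Regularisation estimates}\label{sec:reg}
We call $[s,t]$ \emph{short} if $\ell\le\min\{T,s/2\}$. In that case
$\ell^{1/4}\omega(s)\le1$. Suppose that $[s,t]$ is short and $\tau_k\le\ell$. For
$z\in[s,t]\times\T$ put
\[
\hat u(z)=X^{r-\tau_k}(z),\qquad R_k=b_k(u)-b_k(\hat u).
\]
By \eqref{approx}, $R_k\prec k^{a-\bb}$. Let $\rho_j=2^j\tau_k$, and choose $n$ with
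$\ell/2<\rho_n\le\ell$, so that $n\lesssim\log N$. By \eqref{negl} and Lemma
\ref{lem:Psi}(a),(c),
\begin{equation}\label{decomp}
b_k(u)=b_k(\hat u)+(R_k-\E^{r-\tau_k}R_k)
+\sum_{j=0}^{n-1}(\Psi_{\rho_j}-\E^{r-\rho_{j+1}}\Psi_{\rho_j})+\Psi_{\rho_n}+\mathscr E_k,
\end{equation}
with $\mathscr E_k\prec k^{-\kappa}\omega(s)^2$. All conditioning times here are at least
$s-\ell$.

\begin{proposition}\label{prop:one}
\begin{enumerate}[(a)]
\item If $[s,t]$ is short and $\tau_k\le\ell$, then
$I_{s,t}[b_k(u)-b_k(X^s)]\prec k^{-\kappa}\ell^{3/4}\omega(s)$.
\item If $\ell\le T$, then $I_{s,t}[b_k(u)]\prec k^{-\kappa}\ell^{1/2}$ for all $k\le4N$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Write $\omega=\omega(s)$ and note that $k^{-1}\le\ell^{1/4}$. By Lemmas \ref{lem:lag} and
\ref{lem:Psi}(b), the last four terms of \eqref{decomp} contribute
\[
\prec k^{a-\bb-2}\ell^{1/2}
+k^{-\kappa}\Big(\sum_{j<n}\rho_j^{1/4}\ell^{1/2}\omega+\ell^{3/4}\omega+\ell\omega^2\Big)
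\lesssim k^{-\kappa}\ell^{3/4}\omega ,
\]
where we used \eqref{exp}.

It remains to treat $b_k(\hat u)-b_k(X^s)$. For $r\le s+\tau_k$ we have
$\hat u-X^s\prec\tau_k^{(1+\bb)/4}$. These times therefore contribute
$\prec k^{a-4-\bb}\le k^{-\kappa}\ell^{3/4}$. On $[s+\tau_k,t]$ we apply Lemma
\ref{lem:space} with $Y=\ell^{(1+\bb)/4}$. Indeed, \eqref{approx} gives $\hat u-X^s\prec Y$
and $\sigma(Z^{r-\tau_k})-\sigma(Z^s)\prec\ell^{\bb/4}\le kY$. The resulting bound is
\[
k^{a-2}\ell^{(2+\bb)/4}\le k^{a-1-\bb}\ell^{3/4}\le k^{-\kappa}\ell^{3/4}.
\]

(b) If $\ell<\tau_k$, use the trivial bound $k^a\ell\prec k^{a-2}\ell^{1/2}$. If
$\ell\ge\tau_k$ and the interval is short, use (a) and Lemma \ref{lem:J}. A general interval
is cut by the points $(2/3)^it$ into short ones, and the square roots of their lengths have
sum $O(\ell^{1/2})$.
\end{proof}

\begin{proposition}\label{prop:two}
Let $u$ and $v$ be $1$-controlled for $(b,\sigma)$ and $(\tilde b,\tilde\sigma)$, where
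$\tilde b_l=b_l$ for $l\le\Lambda k$ and $\|\sigma-\tilde\sigma\|_\infty\lesssim N^{-\bb}$.
Let $\vartheta\ge1/N$, $t_0\le t\le t_0+\vartheta\le1$ and $E\in\F_{t_0}$. Suppose that
\[
\one_E(u-v)\prec W\ \text{ on }[t_0,t]\times\T,\qquad\text{where}\quad
\vartheta(t_0+\vartheta)^{-1/2}\le W\le1 .
\]
Then $\one_EI_{t_0,t}[b_k(u)-b_k(v)]\prec(k^{-\kappa}+\vartheta^{\bb-3/4})W$.
\end{proposition}
\begin{proof}
Cut $[t_0,t]$ at the points $t_0+(2/3)^i(t-t_0)$. Each piece $[s,s+\ell]$ has $s=t_0+2\ell$,
so it is short. The pieces with $\ell<\tau_k$ have total length at most $3\tau_k$, and they
contribute $\prec\tau_kk^{a+1}W\prec k^{a-3}W$. There are $O(\log N)$ other pieces. On each
of them we subtract the decompositions \eqref{decomp} for $u$ and $v$. Since $s-\ell\ge t_0$,
the factor $\one_E$ commutes with all the conditional expectations, and we omit it. Note that
$N^{-1}\le\vartheta\le W$ and $\ell\le\vartheta$.

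The frozen diffusion coefficients of $\hat u$ and $\hat v$ differ by $\prec W^{\bb}$, and so
$\hat u-\hat v\prec W+k^{-1}W^{\bb}$. We apply Lemma \ref{lem:space} with $Y=W^{\bb}$, taking
$U^1=\hat u$, and $U^2=\hat v$ on $E$ and $U^2=\hat u$ off $E$. It bounds the contribution of
$b_k(\hat u)-b_k(\hat v)$ by $\vartheta^{1/4}W^{\bb}\le\vartheta^{\bb-3/4}W$.

Next,
\[
R_k^u-R_k^v\prec\min\{k^{a-\bb},\,k^{a+1}W+k^aW^{\bb}\}\lesssim k^{a+(1-\bb)/2}W^{1/2}.
\]
By Lemma \ref{lem:lag} and \eqref{exp}, the second term of \eqref{decomp} contributes
\[
\prec k^{a-2+(1-\bb)/2}(\ell W)^{1/2}\le k^{a-1-\bb}W\le k^{-\kappa}W .
\]
By Lemmas \ref{lem:lag} and \ref{lem:Psi}(d), each term containing $\Psi$ contributes
$\prec k^{-\kappa}\ell^{1/2}\omega(s)W\le k^{-\kappa}W$.

Finally, we estimate $\mathscr E_k^u$ and $\mathscr E_k^v$ separately. Each contributes
\[
\prec k^{-\kappa}\ell s^{-1/2}\le k^{-\kappa}\ell(t_0+\ell)^{-1/2}
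\le k^{-\kappa}\vartheta(t_0+\vartheta)^{-1/2}\le k^{-\kappa}W.\qedhere
\]
\end{proof}

\section{An a priori estimate}\label{sec:apriori}
Let $\sigma^N$ be the mollification of $\sigma$ at scale $1/N$ by a smooth, compactly
supported probability density. Then $\sigma^N\ge\mu$,
$\|\sigma^N\|_{C^\beta}\le\|\sigma\|_{C^\beta}$ and
$\|\sigma^N-\sigma\|_\infty\lesssim N^{-\bb}$. For bounded predictable $h$, consider the mild
solution of
\begin{equation}\label{approxeq}
(\partial_t-\Delta)v=S_Nb(v)+h+\sigma^N(v)\xi,\qquad v_0=u_0 .
\end{equation}
When $h=0$ we denote it by $u^N$.

\begin{proposition}\label{prop:apriori}
If $|h(r,y)|\le r^{-1/2}$, then $v$ is $1$-controlled for $(S_Nb,\sigma^N)$ with
$\gamma=3/4$, uniformly in $h$. Moreover, $D^0_{s,t}:=I_{s,t}[S_Nb(v)]$ satisfies
\begin{equation}\label{gain}
D^0_{s,t}\prec\ell^{1/2+\kappa/4},\qquad
D^0_{s,t}-J_{s,t}\prec\ell^{3/4+\kappa/4}\omega(s)
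\end{equation}
with $\omega(s)=s^{-1/4}$.
\end{proposition}
\begin{proof}
We have $D_{s,t}=D^0_{s,t}+I_{s,t}[h]$ and
$|I_{s,t}[h]|\lesssim\min\{\ell^{1/2},\ell^{3/4}s^{-1/4}\}$. So $h$ is harmless in
\eqref{Tcon} for every $T$. In this proof $b_k$ denotes the blocks of $S_Nb$, which vanish for
$k>2N$.

\emph{Step 1: if $v$ is $T$-controlled, then \eqref{gain} holds for $\ell\le T$, with the
weight $\omega$ belonging to $T$.} For the first bound, use $|b_k|\lesssim k^a$ for
$k\le\ell^{-1/4}$ and Proposition \ref{prop:one}(b) for the other $k$. If $[s,t]$ is not
short, then $\omega(s)\gtrsim\ell^{-1/4}$, and the second bound follows from the first and
Lemma \ref{lem:J}.

Let $[s,t]$ be short. The frequencies with $\tau_k\le\ell$ satisfy $k\ge\ell^{-1/4}$, and we
sum Proposition \ref{prop:one}(a) over them. The others satisfy $k\le\ell^{-1/4}\log N$. By
\eqref{approx} and \eqref{exp}, they contribute
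\[
\prec\sum_{k\le\ell^{-1/4}\log N}k^{a+1}\ell^{1+(1+\bb)/4}
\prec\ell^{(4+\bb-a)/4}\le\ell^{3/4+\kappa/4}.
\]

\emph{Step 2: if $v$ is $T$-controlled, then it is $T'$-controlled for $T'=T^{1-\kappa/2}$.}
For $\ell\le T$ this follows from Step 1, because
$T^{\kappa/4}(s\wedge T)^{-1/4}\le(s\wedge T')^{-1/4}$. For $\ell>T$, cut $[s,t]$ into at most
$2\ell/T$ pieces of length at most $T$. Step 1 and Lemma \ref{lem:J} give
\begin{equation}\label{long}
|D^0_{s,t}|+|J_{s,t}|\prec\ell\,T^{\kappa/4-1/2}=\ell\,(T')^{-1/2}.
\end{equation}
For $\ell\le T'$ the right-hand side is at most $\min\{\ell^{1/2},\ell^{3/4}(T')^{-1/4}\}$, as
required.

\emph{Step 3: iteration.} Trivially $|D^0_{s,t}|+|J_{s,t}|\lesssim N^2\ell$, so $v$ is
$N^{-4}$-controlled. By Step 2 it is $T_n$-controlled for each fixed $n$, where
$T_n=N^{-4(1-\kappa/2)^n}$. Together with \eqref{long}, this gives \eqref{Tcon} for $T=1$ up
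to a factor $T_n^{-1/2}$. That factor is at most $N^\eps$ once $n$ is large in terms of
$\eps$. Hence $v$ is $1$-controlled, and Step 1 gives \eqref{gain}.
\end{proof}

\section{Stability}\label{sec:stab}
\begin{proposition}\label{prop:stab}
Let $u$ be either $u^{2N}$ or a controlled solution of \eqref{SHE}. For every $p$ there is
$c>0$, depending only on $p$ and the exponents, such that
\[
\|\sup|u-u^N|\|_{L_p}\lesssim N^{-c}.
\]
In the second case the implied constant depends also on the constants in \eqref{con}.
\end{proposition}
\begin{proof}
In both cases $u$ is $1$-controlled for its own coefficients, which we call
$(b^*,\sigma^*)$. We may assume that $N$ is large. The blocks of $b^*$, $S_Nb$ and $b$ agree
up to frequency $N/2$. Put $K=N/(2\Lambda)$. Then
\begin{equation}\label{tail}
D_{s,t}-I_{s,t}[S_Kb(u)]\prec N^{-\kappa}.
\end{equation}
For $u^{2N}$ this follows by summing Proposition \ref{prop:one}(b) over $K<k\le4N$. A
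controlled solution satisfies \eqref{Tcon} for every value of the parameter $N$. Taking this
parameter equal to $k$, we get $\|I_{s,t}[b_k(u)]\|_{L_p}\lesssim k^{-\kappa+\eps}$, and we sum
over $k>K$.

\emph{Step 1: the control.} Set
\[
\vartheta=\lceil N^{\kappa/2}\rceil^{-1},\qquad\eta=\min\{\bb-3/4,\kappa/3\},\qquad
t_j=j\vartheta,\qquad W_j=\vartheta\,t_{j+1}^{-1/2}\quad(0\le j<1/\vartheta).
\]
We construct a solution $v$ of \eqref{approxeq} successively on the intervals
$[t_j,t_{j+1}]$. With $w=u-v$, let $E_0=\Omega$ and
\begin{gather*}
E_j=E_{j-1}\cap\{\|w_{t_j}\|_\infty\le\vartheta^{\eta/2}W_j\},\\
h(r,\cdot)=\vartheta^{-1}\one_{E_j}P_{r-t_j}w_{t_j}\quad\text{for }r\in(t_j,t_{j+1}].
\end{gather*}
On this interval $|h|\le\bar h(r):=\vartheta^{\eta/2}t_{j+1}^{-1/2}\le r^{-1/2}$, and
$\|\bar h\|_{L_2}\prec\vartheta^{\eta/2}$. By Proposition \ref{prop:apriori}, $v$ is
$1$-controlled. In particular $w\prec1$, and $I_{s,t}[(S_Nb-S_Kb)(v)]\prec N^{-\kappa}$ as in
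\eqref{tail}. On $E_j$, for $t\in[t_j,t_{j+1}]$,
\begin{equation}\label{weq}
w_t=\Big(1-\frac{t-t_j}\vartheta\Big)P_{t-t_j}w_{t_j}+e_t,
\end{equation}
where
\[
e_t=D_{t_j,t}-I_{t_j,t}[S_Nb(v)]+M_{t_j,t}[\sigma^*(u)-\sigma^N(v)]
\]
and $D$ is the drift of $u$.

\emph{Step 2: one interval.} Suppose that $\one_{E_j}w\prec W$ on $[t_j,t_{j+1}]\times\T$ for
some $W\in[W_j,1]$. We claim that
\begin{equation}\label{contract}
\one_{E_j}e_t\prec\vartheta^\eta W .
\end{equation}
By \eqref{BDG}, the stochastic integral is
$\prec\vartheta^{1/4}W^{\bb}\le\vartheta^{\bb-3/4}W$. The frequencies
$k\le\vartheta^{-1/3}$ of the drift contribute
$\prec\vartheta\cdot\vartheta^{-(a+1)/3}W\le\vartheta^{\kappa/3}W$. The frequencies
$\vartheta^{-1/3}<k\le K$ are covered by Proposition \ref{prop:two}. The remaining ones
contribute $\prec N^{-\kappa}\lesssim\vartheta W$. This proves \eqref{contract}.

By \eqref{weq} and \eqref{contract}, we may replace $W$ by $\max\{W_j,\vartheta^\eta W\}$.
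Starting from $W=1$ and repeating this $\lceil1/\eta\rceil$ times, we obtain
\begin{equation}\label{wfinal}
\one_{E_j}w\prec W_j\ \text{ on }[t_j,t_{j+1}]\times\T,\qquad
\one_{E_j}w_{t_{j+1}}=\one_{E_j}e_{t_{j+1}}\prec\vartheta^\eta W_j .
\end{equation}
The constants do not depend on $j$, since no induction on $j$ was used.

\emph{Step 3: the coupling succeeds.} By Lemma \ref{lem:basic} and \eqref{kol}, the second
bound in \eqref{wfinal} also holds for $\one_{E_j}\|w_{t_{j+1}}\|_\infty$. As
$W_j\le\sqrt2\,W_{j+1}$, Markov's inequality shows that $\mathbb P(E_j\setminus E_{j+1})$ is
negligible. Summing over $j$, we see that $\mathbb P(E_j^c)$ is negligible, uniformly in $j$.
Since $w\prec1$ and $W_j\le\vartheta^{1/2}$, it follows that $u-v\prec\vartheta^{1/2}$ on
$[0,1]\times\T$.

\emph{Step 4: removing the control.} Apply Lemma \ref{lem:sandwich} with $F$ the truncation
at the levels $\pm\vartheta^{-\eta/4}$. As $v\prec1$ and $u^N\prec1$, the truncation error is
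negligible. Hence $\E|v(z)-u^N(z)|\prec\vartheta^{\eta/4}$, and the same bound holds for
$\E|u(z)-u^N(z)|$. By H\"older's inequality and $u-u^N\prec1$, every $L_q$-norm of
$u(z)-u^N(z)$ is bounded by a negative power of $N$. Lemma \ref{lem:basic} and \eqref{kol}
with $\theta=1/2$ complete the proof.
\end{proof}

\section{Proof of the main result}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
By Proposition \ref{prop:stab}, $(u^N)$ is Cauchy in $L_p(\Omega;C([0,1]\times\T))$. Its
limit $u$ is adapted to the filtration of $\xi$, and
\begin{equation}\label{rate}
\|\sup|u-u^N|\|_{L_p}\lesssim N^{-c}.
\end{equation}
By the same proposition, every controlled solution equals $u$. It remains to show that $u$ is
a controlled solution.

Mark the objects associated with $u^N$ by a superscript $N$. Below, $c>0$ depends on $p$ and
may decrease from line to line. By \eqref{rate} and \eqref{BDG}, the differences
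$D_{s,t}-D^N_{s,t}$ and $X^s-X^{s,N}$ are $O(N^{-c})$ in $L_p$. By Lemma \ref{lem:J}, for
$K\le N/2$,
\[
\|J_{s,t}-J_{s,t}^N\|_{L_p}\lesssim K^{a+1}N^{-c}+K^{-\kappa}.
\]
This is $O(N^{-c})$ when $K$ is a small power of $N$. Therefore \eqref{gain} gives
\[
\|D_{s,t}\|_{L_p}\lesssim N^\eps\ell^{1/2+\kappa/4}+N^{-c},\qquad
\|D_{s,t}-J_{s,t}\|_{L_p}\lesssim N^\eps\ell^{3/4+\kappa/4}s^{-1/4}+N^{-c}.
\]
Choosing $N\asymp\ell^{-1/c}$ and then $\eps$ small, we obtain \eqref{con} with $\gamma=3/4$.

Now Proposition \ref{prop:one}(b), with parameter $N=k$, applies to $u$. Together with
\eqref{kol} it shows that $\sum_kI_{0,\cdot}[b_k(u)]$ converges in
$L_p(\Omega;C([0,1]\times\T))$. To identify the sum, we apply the same proposition to $u^N$.
For $K\le N/2$ this gives
\[
\|D_t(x)-I_{0,t}[S_Kb(u)](x)\|_{L_p}\lesssim N^{-c}+N^\eps K^{-\kappa}+K^{a+1}N^{-c}.
\]
With $N\asymp K^{4/c}$ and $\eps$ small, the right-hand side vanishes as $K\to\infty$. So
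\eqref{drift} holds for $(S_Kb)_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $\delta=\|b-\tilde b\|_{C^\alpha}$, which we may assume to be small, and take
$N\asymp\delta^{-1/3}$. The field $\tilde u^N$ solves \eqref{approxeq} with
$h=(S_N\tilde b-S_Nb)(\tilde u^N)$, and $|h|\lesssim N^a\delta\lesssim N^{-1}$. The argument
in Step 4 of the proof of Proposition \ref{prop:stab} gives
$\|\sup|u^N-\tilde u^N|\|_{L_p}\lesssim N^{-c}$. Together with \eqref{rate} for $u$ and
$\tilde u$, this proves the estimate.

Assumption \ref{ass} remains valid if $\alpha$ is slightly decreased, and $u=\lim u^N$ is not
affected. This gives the statement on convergence in $C^{\alpha-}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Let $a<3/2$, let $g$ be a $k$-block, and take $N=k\vee4$. We bound $g(u)$ trivially for
$r\le2\tau_k$. For later times we use Lemma \ref{lem:lag} and the last claim of Lemma
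\ref{lem:mean}. Combined with the trivial bound $k^a\ell$, this yields
\[
\|I_{s,t}[g(u)](x)\|_{L_p}\lesssim
k^\eps\big(\min\{k^a\ell,k^{a-2}\ell^{1/2}\}+k^{-\kappa}\ell^{3/4}\big).
\]
Summing over the blocks of $b$, we get
$\|D_{s,t}(x)\|_{L_p}\lesssim\ell^{1-a/4-\eps}+\ell^{3/4}\lesssim\ell^{5/8}$. Summing over
the blocks of any $f\in C^\infty$ and using \eqref{kol}, we get
\[
\|\sup|I_{0,\cdot}[f(u)]|\|_{L_p}\lesssim\|f\|_{C^{\alpha}}.
\]
The same holds for $\alpha'$ slightly smaller than $\alpha$. Apply it to $f=S_Nb-b^n$ and let
$N\to\infty$. The supremum in \eqref{drift} then has $L_p$-norm
$O(\|b-b^n\|_{C^{\alpha'}})$, so $u$ is a regularised solution.

Conversely, consider a regularised solution of class $\mathscr U^\gamma$, with $\gamma\ge1/2$
and $\gamma>(1+a)/4$. By Lemma \ref{lem:J},
$\|D_{s,t}-J_{s,t}\|_{L_p}\lesssim\ell^\gamma+\ell^{1-a/4-\eps}$. Since $a<3/2$, we have
$1-a/4>(1+a)/4$. So this solution is controlled, and (i) applies.
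\end{proof}

\section{Optimality of the threshold}\label{sec:sharp}
\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $\nu$ be the law of $\Theta+B$ on $C(\T)/2\pi\mathbb Z$, where $B$ is a standard Brownian
bridge and $\Theta$ is an independent uniform variable on $[0,2\pi]$. Let $U$ be smooth and
$2\pi$-periodic. Equation \eqref{SHE} with $b=-U'$ and $\sigma\equiv\sqrt2$ is a gradient
system on this space. It preserves the Gibbs measure proportional to
$\exp(-\int_\T U(u(x))\,dx)\,\nu(du)$. This classical fact (cf.\ \cite{Fu}) holds for the
Galerkin approximations and passes to the limit.

When $U=0$, the nonzero Fourier modes are independent Ornstein--Uhlenbeck processes and the
zero mode is an independent Brownian motion on the circle. So $\nu$ is the only probability
measure preserved by the time-one transition operator $\mathcal P$ of the driftless equation.

Fix a smooth $2\pi$-periodic function $\chi\not\equiv0$ which vanishes on $[0,\pi]$, and put
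\[
\phi_n(x)=\chi(x)\,n^{-1/2}\sum_{j=n+1}^{2n}\cos(2^jx),\qquad U_n=\phi_n',\qquad b^n=-U_n'.
\]
The blocks of the lacunary sum are uniformly bounded, and multiplication by $\chi$ is bounded
on $\mathscr B^0_{\infty,\infty}$. Hence $\|b^n\|_{C^{-2}}\lesssim n^{-1/2}$. On the other
hand, $\int_0^{2\pi}\phi_n\to0$ and $\int_0^{2\pi}\phi_n^2\to\frac12\int_0^{2\pi}\chi^2$.

Let $Y_n=\int_0^1U_n(\Theta+B_x)\,dx$. Then $\E Y_n=0$ and, for large $n$,
\[
\E Y_n^2=\sum_{m\ne0}m^2|\hat\phi_n(m)|^2\int_0^1e^{-m^2x(1-x)/2}\,dx
\asymp\sum_{m\ne0}|\hat\phi_n(m)|^2\asymp1 .
\]

We claim that $\sup_n\E e^{\lambda Y_n}<\infty$ for every $\lambda\in\R$. By the
Cauchy--Schwarz inequality and time reversal, it suffices to consider the integral over
$[0,1/2]$. There the law of the bridge has a bounded density with respect to that of a
Brownian motion. So we may replace $\Theta+B$ by a Brownian motion $\tilde B$. If
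$\Phi_n'=\phi_n$, It\^o's formula gives
\[
\tfrac12\int_0^{1/2}U_n(\tilde B_x)\,dx
=\Phi_n(\tilde B_{1/2})-\Phi_n(\tilde B_0)-\int_0^{1/2}\phi_n(\tilde B_x)\,d\tilde B_x .
\]
The functions $\phi_n$ are periodic and bounded in $L_2([0,2\pi])$. Hence
$|\Phi_n(x)-\Phi_n(x')|\lesssim1+|x-x'|$. Also
$\E\int_0^\delta\phi_n^2(\tilde B_x)\,dx\lesssim\delta^{1/2}$ for $\delta\le1$, uniformly in
$n$ and in the starting point. By Khasminskii's lemma, all exponential moments of the
quadratic variation of the martingale are bounded in $n$. The claim follows.

Let $A_n=\E e^{-Y_n}=1+\E(e^{-Y_n}-1+Y_n)$. The function $e^{-y}-1+y$ is nonnegative, and it
is bounded away from zero outside each neighbourhood of $0$. The moment bounds above and the
Paley--Zygmund inequality therefore give $\liminf_nA_n>1$.

The invariant densities $G_n=e^{-Y_n}/A_n$ are bounded in $L_2(\nu)$. Let $G$ be a weak limit
along a subsequence. On the set of loops with values in $(0,\pi)$, which has positive
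$\nu$-measure, we have $Y_n=0$. So $G<1$ on this set.

Suppose that for every $u_0$ the solutions at time $1$ converge in law to the driftless one.
Let $\mathcal P^n$ be the time-one transition operator for the drift $b^n$. For bounded
continuous $F$ we then have $\mathcal P^nF\to\mathcal PF$ pointwise, and hence in $L_2(\nu)$.
Passing to the limit in
\[
\int(\mathcal P^nF)\,G_n\,d\nu=\int F\,G_n\,d\nu
\]
shows that $\mathcal P$ preserves the probability measure $G\nu$. Thus $G=1$, a
contradiction.
\end{proof}

\end{document}
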